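# Pólya's eigenvalue inequalities in a magnetic field and in constant curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a constant magnetic field, Pólya's conjecture becomes a comparison between the Dirichlet and Neumann counting functions of a planar domain and the integrated density of states of the Landau Hamiltonian. This comparison was known for tiling domains. We prove it for all simply connected domains, at every energy and field strength, and we show that both halves fail for suitable annuli. We also prove both Pólya inequalities for simply connected domains in the hyperbolic plane, a sharp version on the sphere, and a Robin version. The method resembles an idea of Polterovich and Sodin: lift a closed curve together with derivative data, and compare the number of full turns of the lift with an area integral.

## 1. Introduction

Write $\lambda_1\le\lambda_2\le\cdots$ for the Dirichlet eigenvalues and $\mu_0\le\mu_1\le\cdots$ for the Neumann eigenvalues of a domain $\Omega$ of area $|\Omega|$. Let $N_D^{<}(E)$ and $N_N^{<}(E)$ count the eigenvalues below $E$, and let $N_D^{\le}(E)$ and $N_N^{\le}(E)$ count those at most $E$. Pólya's conjecture for the planar Laplacian is

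$$\mu_k\le \frac{4\pi k}{|\Omega|}\le\lambda_k\qquad(k\ge1).\tag{1}$$

### Previous results

Inequality (1) was proved for tiling domains by Pólya and Kellner [P, K], and for the disc by Filonov, Levitin, Polterovich and Sher [FLPS]. Tang and Wang [TW1, TW2] recently proved it, in strict form, for bounded simply connected Euclidean domains (Lipschitz in the Neumann case).

For the magnetic Laplacian with constant field $B>0$, Frank, Loss and Weidl [FLW] showed that the Dirichlet inequality in (1) is false. The Weyl term has to be replaced by the integrated density of states

$$\mathcal N_B(E)=\frac B{2\pi}\,\#\{n\ge0:(2n+1)B<E\}.$$

The magnetic form of Pólya's problem asks whether

$$N_D^<(E)\le|\Omega|\,\mathcal N_B(E)\le N_N^<(E)\qquad\text{for all }E.\tag{2}$$

The following was known.

- Inequality (2) holds for tiling domains. The Dirichlet half is in [FLW], and the Neumann half is due to Frank [F].
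- For general domains, these papers prove the corresponding inequalities for Riesz means of order at least one. Also $N_D^<(E)\le E|\Omega|/2\pi$ [FLW], which is asymptotically twice the bound in (2).
- On smooth simply connected domains, Fournais, Frank, Goffeng, Kachmar and Sundqvist [FFGKS] proved the Neumann bound at the lowest Landau level.
- For the disc, Baur [B] found exact Dirichlet counts at the Landau levels and conjectured their Neumann counterpart.

In curved geometry, Dai and Zhao [DZ] treat the Dirichlet problem on hyperbolic balls, and (1) is known for the two-dimensional hemisphere (see [FMS]). To my knowledge, no bound with Pólya's constant was known for general simply connected domains in either geometry.

### New results

Let $\mathbb M_\kappa$ be the hyperbolic plane, the Euclidean plane or the unit sphere, with curvature $\kappa=-1,0,1$. Let $\Omega\subsetneq\mathbb M_\kappa$ be a domain of finite area.

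In Neumann statements we assume that $\overline\Omega$ is a compact proper subset of $\mathbb M_\kappa$ and that the embedding $H^1(\Omega)\subset L^2(\Omega)$ is compact. Bounded Lipschitz domains qualify. A simply connected domain is called *smooth* if it is relatively compact and bounded by a smooth Jordan curve.

For $B\ge0$, the magnetic Laplacian is the operator of the form $\int_\Omega|(d-iA)u|^2$, where $dA=B\,d\mathrm{Area}$. The real one-form $A$ is smooth on all of $\mathbb M_\kappa$, except at one point outside $\Omega$ when $\kappa=1$. In Neumann statements that point is taken outside $\overline\Omega$.

**Theorem 1 (magnetic Pólya problem).** *Let $\kappa=0$ and $B>0$.*

*(a) Both inequalities in (2) hold for every simply connected $\Omega$.*

*(b) Each of the two inequalities fails for some circular annulus.*

**Theorem 2 (hyperbolic plane).** *For $B=0$, both inequalities in (1) hold for every simply connected domain in the hyperbolic plane.*

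**Theorem 3 (sphere).** *For $B=0$, every smooth simply connected $\Omega\subset\mathbb S^2$ and every integer $\ell\ge1$,*

$$N_D^{\le}(\ell(\ell+1))\le\frac{\ell(\ell+1)|\Omega|}{4\pi}\le N_N^<(\ell(\ell+1)).$$

*The hemisphere gives equality in both inequalities for every $\ell$.*

Some restriction on the energy is needed on the sphere. For the complement of a shrinking cap, $\lambda_1\to0$ and $\mu_1|\Omega|\to8\pi$.

The positive results are cases of one theorem. Put

$$\Lambda_m=(2m+1)B+\kappa m(m+1).$$

Call $E$ *admissible* if one of the following holds:

- **(F)** $E=\Lambda_n$ for some $n\ge0$, and $E>\Lambda_m$ for $0\le m<n$;
- **(I)** $E>\Lambda_m$ for every integer $m\ge0$.

For smooth $\Omega$ and real $\sigma\in C^\infty(\partial\Omega)$, let $N_\sigma$ be the counting function of the Robin problem. Its form is the Neumann form plus $\oint_{\partial\Omega}\sigma|u|^2ds$.

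**Theorem 4.** *If $\Omega$ is simply connected and $E$ is admissible, then*

$$N_D^<(E)\le\frac{(E-B)|\Omega|}{4\pi},\qquad N_N^{\le}(E)\ge\frac{(E+B)|\Omega|}{4\pi}.\tag{3}$$

*If $\Omega$ is smooth, then also*

$$N_\sigma^{\le}(E)\ge\frac{(E+B)|\Omega|}{4\pi}-\frac1{2\pi}\oint_{\partial\Omega}\sigma\,ds.\tag{4}$$

*For smooth $\Omega$ in case (F), these bounds hold for $N_D^{\le}$, $N_N^<$ and $N_\sigma^<$ respectively.*

For $B=0$ and $\kappa\le0$, (4) gives a bound on the Robin eigenvalues $\mu_0^\sigma\le\mu_1^\sigma\le\cdots$:

$$\mu_k^\sigma\,|\Omega|\le\max\Big(0,\ 4\pi k+2\oint_{\partial\Omega}\sigma\,ds\Big).$$

At $\sigma=0$ this is Pólya's Neumann inequality. At $\sigma=-2\pi k/|\partial\Omega|$ it is the Hersch–Payne–Schiffer inequality for the $k$-th Steklov eigenvalue [HPS].

The case $\kappa=B=\sigma=0$ recovers the non-strict form of the Tang–Wang theorems, and no novelty is claimed for that statement. Theorem 1(b) does not decide the nonmagnetic conjecture for domains with holes.

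### Method and credits

Polterovich and Sodin [PS] count the components of level sets by lifting each curve, with its normal, to the unit circle bundle. Even a very short curve makes a full turn there, and the total turning is controlled by an area integral. This compares an integer count with an integral, without any control on the shape of the curves.

We similarly lift $\partial\Omega$, using $n$ derivatives in place of one, so that the lift takes values in a unitary group. The turning of its determinant is an area integral. The Toeplitz index theorem then converts full turns into eigenvalue counts. For the Dirichlet problem on the sphere with $n=1$, the lift is to the unit tangent bundle, as in [PS].

Several ingredients have precedents. Tang and Wang use an infinite-dimensional unitary transport of boundary derivatives and an area identity; their Dirichlet proof tracks eigenphase crossings. The case $n=0$ of Proposition 7(b) is the index argument of [FFGKS]. Our chains are the classical Landau and Toda ladders, and a related ladder is used on closed spheres in [LWX]. The series in Section 4.2 are truncations of the normalizing sums of the $z$-measures of [BO].

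## 2. Chains and an energy identity

In Sections 2 and 3, norms and integrals are Euclidean. We write $z=x+iy$, $\partial=\partial_z$ and $\bar\partial=\partial_{\bar z}$.

Let $\varphi_0,\dots,\varphi_n$ be smooth real functions on an open set $U\subset\mathbb C$. Put

$$a_m=e^{\varphi_m-\varphi_{m+1}}\ \ (0\le m<n),\qquad a_n=0,\qquad b_m=2\partial\bar\partial\varphi_m .$$

We call $(\varphi_m)$ a *chain* if

$$b_m=a_{m-1}^2-a_m^2\qquad(1\le m\le n).\tag{5}$$

In that case $b_1+\dots+b_n=a_0^2$. Define

$$A_m=\partial_x\varphi_m\,dy-\partial_y\varphi_m\,dx,\qquad D_m=\partial-(\partial\varphi_m),\qquad \bar D_m=\bar\partial+(\bar\partial\varphi_m).$$

Then $(d-iA_m)f=D_mf\,dz+\bar D_mf\,d\bar z$ and $dA_m=2b_m\,dx\wedge dy$.

Fix a chain and a smooth simply connected domain $\Omega\Subset U$. The associated quadratic form is

$$Q(u)=\int_\Omega|(d-iA_0)u|^2-(4a_0^2+2b_0)|u|^2.$$

For $X=(X_0,\dots,X_n)\in C^\infty(\overline\Omega;\mathbb C^{n+1})$, set $X_{n+1}=0$ and

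$$L_m=\bar D_mX_m-a_mX_{m+1}\quad(0\le m\le n),$$

$$R_m=D_{m+1}X_{m+1}+a_mX_m\quad(0\le m<n).$$

Let $J=\operatorname{diag}(2^{-1/2},1,\dots,1)$. Let $C$ be the matrix whose only nonzero entries are $C_{1,0}=\sqrt2\,a_0$ and $C_{m+1,m}=a_m$ for $1\le m<n$; if $n=0$, put $C=0$. Define the skew-Hermitian matrix of one-forms

$$\omega=-i\operatorname{diag}(A_0,\dots,A_n)+C\,dz-C^*d\bar z.$$

**Lemma 5.** *With $u=X_0$ and $Y=JX$,*

$$Q(u)=4\|L\|^2-4\|R\|^2+2\operatorname{Im}\oint_{\partial\Omega}Y^*(dY+\omega Y).\tag{6}$$

*Proof.* Since $d\bar z\wedge dz=2i\,dx\wedge dy$, Stokes' theorem gives

$$\beta_m:=\tfrac12\operatorname{Im}\oint\bar X_m(d-iA_m)X_m=\int_\Omega|D_mX_m|^2-|\bar D_mX_m|^2-b_m|X_m|^2.$$

For $m<n$ we have $\bar\partial a_m=a_m\bar\partial(\varphi_m-\varphi_{m+1})$, so Stokes' theorem also gives

$$\gamma_m:=\operatorname{Im}\oint a_m\bar X_{m+1}X_m\,dz=2\operatorname{Re}\int_\Omega a_m\Big(\bar X_{m+1}\bar D_mX_m+X_m\overline{D_{m+1}X_{m+1}}\Big).$$

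Expand $\|R\|^2-\|L\|^2$. The mixed terms add up to $\sum\gamma_m$. By (5), the terms without derivatives have integrand

$$\sum_{m<n}a_m^2\big(|X_m|^2-|X_{m+1}|^2\big)=a_0^2|u|^2-\sum_{m\ge1}b_m|X_m|^2.$$

Hence

$$\|R\|^2-\|L\|^2=\sum_{m\ge1}\beta_m+\sum_{m<n}\gamma_m-\int_\Omega\big(|\bar D_0u|^2-a_0^2|u|^2\big).$$

On the other hand, $|(d-iA_0)u|^2=2|D_0u|^2+2|\bar D_0u|^2$, so

$$\tfrac14Q(u)=\int_\Omega\big(|\bar D_0u|^2-a_0^2|u|^2\big)+\tfrac12\beta_0.$$

Add the last two identities. By the definitions of $J$ and $C$,

$$\tfrac12\beta_0+\sum_{m\ge1}\beta_m+\sum_{m<n}\gamma_m=\tfrac12\operatorname{Im}\oint Y^*(dY+\omega Y).$$

This proves (6). ∎

## 3. Counting full turns

A Riemann map $F:\mathbb D\to\Omega$ extends to a diffeomorphism of the closures. Parametrize $\partial\Omega$ by $t\mapsto F(e^{it})$.

Let $H_{\ge0}$, $H_{\le0}$ and $H_{<0}$ be the subspaces of $L^2(S^1;\mathbb C^d)$ with Fourier modes in the indicated ranges. Write $\Pi_{\ge0}$ and so on for the orthogonal projections. Smooth elements of $H_{\ge0}$ extend to holomorphic functions in $C^\infty(\overline\Omega;\mathbb C^d)$. Smooth elements of $H_{\le0}$ extend to antiholomorphic ones.

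We use the Gohberg–Krein index theorem [BS]. If $G:S^1\to GL_d(\mathbb C)$ is smooth, then $\Pi_{\ge0}G$ is Fredholm on $H_{\ge0}$, and

$$\operatorname{ind}\big(\Pi_{\ge0}G:H_{\ge0}\to H_{\ge0}\big)=-\operatorname{wind}\det G.\tag{7}$$

Reflecting $t\mapsto-t$ and dropping the constant mode from the target gives

$$\operatorname{ind}\big(\Pi_{<0}G:H_{\le0}\to H_{<0}\big)=\operatorname{wind}\det G+d.\tag{8}$$

For either operator, $h$ is smooth whenever its image is smooth. Indeed, the image differs from $Gh$ by a function with rapidly decreasing Fourier coefficients, because $G$ is smooth.

**Lemma 6 (the lift).** *Let $\eta(t)$ be a smooth, $2\pi$-periodic, skew-Hermitian $d\times d$ matrix, and put*

$$T=\frac i{2\pi}\int_0^{2\pi}\operatorname{tr}\eta\,dt.$$

*Let $I$ be either $[0,1)$ or $(0,1]$. There are a Hermitian matrix $\Theta$ with spectrum in $I$ and a smooth loop $g:S^1\to U(d)$ such that*

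$$\operatorname{wind}\det g=T+\operatorname{tr}\Theta,$$

*and such that, for every smooth periodic $Y$ and $Z=g^{-1}Y$,*

$$\operatorname{Im}\int_0^{2\pi}Y^*(Y'+\eta Y)\,dt=2\pi\sum_{p\in\mathbb Z}\hat Z_p^*(p+\Theta)\hat Z_p.\tag{9}$$

*Proof.* The solution of $W'=-\eta W$, $W(0)=\mathrm{Id}$, is unitary. Write $W(2\pi)=e^{-2\pi i\Theta}$ with the spectrum of $\Theta$ in $I$, and put $g(t)=W(t)e^{it\Theta}$. Since $W(t+2\pi)=W(t)W(2\pi)$, the function $g$ is periodic.

The logarithmic derivative of $\det g$ is $-\operatorname{tr}\eta+i\operatorname{tr}\Theta$, which gives the winding number. Finally, $Y'+\eta Y=g(Z'+i\Theta Z)$, and Parseval's identity gives (9). ∎

**Proposition 7.** *(a) Let $\mathcal V\subset C^\infty(\overline\Omega)$ be a finite-dimensional space of functions vanishing on $\partial\Omega$. If $Q\le0$ on $\mathcal V$, then*

$$\dim\mathcal V\le\frac1\pi\int_\Omega a_0^2.$$

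*(b) For real $\sigma\in C^\infty(\partial\Omega)$, the form $Q(u)+\oint\sigma|u|^2ds$ is negative definite on a subspace of $C^\infty(\overline\Omega)$ of dimension at least*

$$\frac1\pi\int_\Omega(a_0^2+b_0)-\frac1{2\pi}\oint\sigma\,ds.$$

*Proof.* The operators $\partial$ and $\bar\partial$ are surjective on $C^\infty(\overline\Omega)$: extend the right-hand side to a compactly supported smooth function and convolve with the fundamental solution. Hence $D_m=e^{\varphi_m}\partial e^{-\varphi_m}$ and $\bar D_m=e^{-\varphi_m}\bar\partial e^{\varphi_m}$ are also surjective.

*Part (b).* The system $L=0$ is triangular. Solving it recursively gives an upper triangular matrix $\Gamma$, smooth on $\overline\Omega$, whose columns are solutions and whose diagonal entries are $e^{-\varphi_m}$. Thus $\det\Gamma>0$, and $X=\Gamma h$ satisfies $L=0$ for every holomorphic vector $h$.

Since $|u|^2=2|Y_0|^2$, adding $\oint\sigma|u|^2ds$ to (6) amounts to replacing $\omega|_{\partial\Omega}$ by

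$$\eta\,dt=\omega|_{\partial\Omega}+i\sigma\operatorname{diag}(1,0,\dots,0)\,ds.$$

Apply Lemma 6 with $d=n+1$ and $I=[0,1)$. By Stokes' theorem and (5),

$$T=\frac1{2\pi}\sum_{m=0}^n\oint A_m-\frac1{2\pi}\oint\sigma\,ds=\frac1\pi\int_\Omega(a_0^2+b_0)-\frac1{2\pi}\oint\sigma\,ds.$$

Put $G=g^{-1}J\Gamma$ on the boundary. By (7), the kernel of $\Pi_{\ge0}G$ in $H_{\ge0}$ has dimension at least $T+\operatorname{tr}\Theta\ge T$.

Let $h\ne0$ lie in this kernel. It is smooth, so we may extend it holomorphically and set $X=\Gamma h$. Then $L=0$. Moreover, $Z=Gh$ is nonzero and has only modes $p\le-1$, for which $p+\Theta$ is negative definite. By (6) and (9),

$$Q(X_0)+\oint\sigma|X_0|^2ds<0.$$

In particular, the linear map $h\mapsto X_0$ is injective on the kernel. Its image is the required subspace.

*Part (a).* For each $u\in\mathcal V$, solve $R=0$ recursively with $X_0=u$. This gives a vector $X^u=(X_1,\dots,X_n)$, which we choose to depend linearly on $u$.

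In the same way, the system $R=0$ with $X_0=0$ has a lower triangular $n\times n$ solution matrix $\widetilde\Gamma$ with diagonal entries $e^{\varphi_1},\dots,e^{\varphi_n}$. For every antiholomorphic $h$, the vector

$$X=(u,\ X^u+\widetilde\Gamma h)$$

satisfies $R=0$.

Since $u=0$ on $\partial\Omega$, the boundary term in (6) involves only the block of $\omega$ with indices $1,\dots,n$. Apply Lemma 6 to this block, with $d=n$ and $I=(0,1]$. Now $T=\frac1\pi\int_\Omega a_0^2$. Consider

$$\mathcal S:\mathcal V\oplus H_{\le0}\to H_{<0},\qquad \mathcal S(u,h)=\Pi_{<0}\,g^{-1}(X^u+\widetilde\Gamma h).$$

By (8), this operator is Fredholm, with

$$\operatorname{ind}\mathcal S=\dim\mathcal V+n-T-\operatorname{tr}\Theta\ \ge\ \dim\mathcal V-T.$$

(For $n=0$ the Hardy spaces are zero and the same formula holds.) It suffices to show that $\mathcal S$ is injective, since its index is then at most zero.

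Suppose $\mathcal S(u,h)=0$. Then $h$ is smooth, and $Z=g^{-1}(X^u+\widetilde\Gamma h)$ has only modes $p\ge0$. By (6) and (9),

$$0\ge Q(u)=4\|L\|^2+4\pi\sum_{p\ge0}\hat Z_p^*(p+\Theta)\hat Z_p.$$

Each matrix $p+\Theta$ here is positive definite. So $L=0$ in $\Omega$ and $X=0$ on $\partial\Omega$.

The equation $L_n=0$ says that $e^{\varphi_n}X_n$ is holomorphic. It vanishes on the boundary, so $X_n=0$. The equations $L_{n-1}=0,\dots,L_0=0$ then give $X_{n-1}=0,\dots,X_0=0$ in turn. Thus $u=0$ and $h=0$. ∎

## 4. Theorem 4 for smooth domains

Use the conformal coordinate in which the metric is

$$\rho\,|dz|^2,\qquad \rho=\frac4{(1+\kappa|z|^2)^2}.$$

Here $U=\mathbb D$ if $\kappa=-1$, and $U=\mathbb C$ otherwise. On the sphere we project from a point outside $\overline\Omega$. Put

$$\psi=\kappa^{-1}\log(1+\kappa|z|^2)\quad(\kappa\ne0),\qquad \psi=|z|^2\quad(\kappa=0).$$

Then $\partial\bar\partial\psi=e^{-2\kappa\psi}=\rho/4$. By gauge invariance we may take $A=B(\psi_x\,dy-\psi_y\,dx)$. The magnetic Laplacian minus $E$ has the form

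$$\mathfrak q(u)=\int_\Omega\big(|(d-iA)u|^2-E\rho|u|^2\big)\,dx\,dy.$$

This is the form $Q$ of any chain that satisfies

$$\varphi_0=B\psi+\text{const},\qquad a_0^2=(E-B)\rho/4.\tag{10}$$

For such a chain $b_0=B\rho/2$, so

$$\frac1\pi\int_\Omega a_0^2=\frac{(E-B)|\Omega|}{4\pi},\qquad \frac1\pi\int_\Omega(a_0^2+b_0)=\frac{(E+B)|\Omega|}{4\pi}.\tag{11}$$

The Robin term depends only on the measure $\sigma\,ds$, so passing to Euclidean arclength does not affect it.

For $m\in\mathbb Z$, write $r_m=E-\Lambda_m$.

### 4.1. Case (F)

Here $r_0,\dots,r_{n-1}>0$ and $r_n=0$. Set

$$\varphi_m=(B+\kappa m)\psi-\tfrac12\sum_{0\le j<m}\log r_j\qquad(0\le m\le n).$$

Then $a_m^2=r_m\rho/4$ and $b_m=(B+\kappa m)\rho/2$. Since $r_{m-1}-r_m=2(B+\kappa m)$, this is a chain, and it satisfies (10).

Proposition 7, (11) and the min–max principle give the claimed bounds for $N_D^{\le}$, $N_N^<$ and $N_\sigma^<$. In part (a) of the proposition, we take $\mathcal V$ to be the span of the Dirichlet eigenfunctions with eigenvalue at most $E$.

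### 4.2. Case (I)

Now either $\kappa=-1$ or $\kappa=B=0$. For $m<0$ we have $\Lambda_m\le0\le\Lambda_0$, so $r_m>0$ for all $m\in\mathbb Z$. The construction of Section 4.1 does not terminate. We replace it by an approximation.

**Lemma 8.** *For each $n\ge1$ there is a chain $(\varphi_0,\dots,\varphi_n)$ on $U$ such that, as $n\to\infty$,*

$$\varphi_0-\varphi_0(0)\to B\psi,\qquad a_0^2\to(E-B)\rho/4\qquad\text{in }C^\infty_{\rm loc}(U).$$

*Proof.* Fix $n$ and define

$$K(z)=\sum_{j\ge0}p_j|z|^{2j},\qquad p_j=\frac{r_{n-1}r_{n-2}\cdots r_{n-j}}{(j!)^2},\qquad p_0=1.$$

The series converges on $U$, since $p_j/p_{j-1}\to-\kappa$. Put $\tau_0=1$ and

$$\tau_k=\det\big(\partial^i\bar\partial^jK\big)_{0\le i,j<k}.$$

The Cauchy–Binet formula and the Wronskian of monomials give

$$\tau_k=\sum_{x_1>\dots>x_k\ge0}\ \prod_ip_{x_i}\prod_{i<j}(x_i-x_j)^2\ |z|^{2\sum x_i-k(k-1)}.\tag{12}$$

In particular, $\tau_k>0$ on $U$. The Desnanot–Jacobi identity, applied to the last two rows and columns of the matrix defining $\tau_{k+1}$, gives

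$$\partial\bar\partial\log\tau_k=\frac{\tau_{k+1}\tau_{k-1}}{\tau_k^2}\qquad(k\ge1).$$

Set

$$\varphi_m=\tfrac12\log\frac{\tau_{n-m+1}}{\tau_{n-m}}\qquad(0\le m\le n).$$

Then $a_m^2=\partial\bar\partial\log\tau_{n-m}$ for $0\le m\le n$, and (5) follows. So this is a chain.

To find its limit, write $x_i=\nu_i+k-i$ in (12), where $\nu$ is a partition with at most $k$ rows. Let $H_\nu$ be the product of its hook lengths, and let $c(\square)=j-i$ be the content of the box $(i,j)$. The hook formula [M, Ch. I] reads

$$\frac{\prod_{i<j}(x_i-x_j)}{\prod_ix_i!}=\frac1{H_\nu}.$$

Hence, for every integer $m<n$,

$$\frac{\tau_{n-m}(z)}{\tau_{n-m}(0)}=\sum_{\nu:\ \text{at most }n-m\text{ rows}}\frac{|z|^{2|\nu|}}{H_\nu^2}\prod_{\square\in\nu}r_{m-c(\square)}.\tag{13}$$

We claim that the same sum over all partitions equals $e^{r_m\psi}$. For $\kappa=B=0$, all $r_j$ equal $E$, and the claim follows from $\sum_{|\nu|=j}H_\nu^{-2}=1/j!$.

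For $\kappa=-1$, the polynomial $c\mapsto r_{m-c}$ is monic and quadratic. Write it as $(c+s)(c+s')$, where $s,s'\in\mathbb C$ and $ss'=r_m$. The claim is then the power series identity

$$\sum_\nu\frac{t^{|\nu|}}{H_\nu^2}\prod_{\square\in\nu}(s+c(\square))(s'+c(\square))=(1-t)^{-ss'}.$$

For positive integers $s,s'$, this is Cauchy's identity for Schur functions combined with the hook-content formula [M, Ch. I, §§3–4]. Each coefficient is a polynomial in $s,s'$, so the identity holds for all complex $s,s'$.

All terms in (13) are nonnegative. Its coefficients, as a series in $|z|^2$, therefore lie between $0$ and those of $e^{r_m\psi}$. The two series agree through degree $n-m$. So for fixed $m$, (13) converges to $e^{r_m\psi}$ in $C^\infty_{\rm loc}(U)$.

Take $m=0$ and $m=-1$, and note that $r_0=E-B$ and $r_{-1}=E+B$. We get

$$\varphi_0-\varphi_0(0)\to\tfrac12(r_{-1}-r_0)\psi=B\psi,\qquad a_0^2=\partial\bar\partial\log\tau_n\to r_0\rho/4.\qquad∎$$

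We will use the following stability fact twice.

**(S)** Let $\mathfrak q$ be the form of one of our operators minus $E$. Suppose that Hermitian forms $\mathfrak q_j$ converge to $\mathfrak q$ in norm on its form domain. Then, for large $j$:

- $\mathfrak q_j$ is negative definite on the span of the eigenfunctions with eigenvalue below $E$;
- $\mathfrak q_j$ is positive definite on a subspace of codimension $N^{\le}(E)$.

Indeed, the spectrum is discrete, so there is $\delta>0$ such that $\mathfrak q\le-\delta\|\cdot\|_{H^1}^2$ on the spectral subspace below $E$, and $\mathfrak q\ge\delta\|\cdot\|_{H^1}^2$ on the spectral subspace above $E$.

By Lemma 8, the forms $Q$ of the approximating chains converge to $\mathfrak q$ in norm on $H^1(\Omega)$. The integrals in Proposition 7 converge to the values in (11). Proposition 7(a) and the first part of (S) give the Dirichlet bound in (3). Proposition 7(b) and the second part of (S), applied to the Robin form, give (4). This proves Theorem 4 for smooth domains.

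## 5. Rough boundaries and the main theorems

**Dirichlet conditions.** The form $\mathfrak q$ is negative definite on a subspace of $C_c^\infty(\Omega)$ of dimension $N_D^<(E)$. All functions in this subspace are supported in one smooth simply connected subdomain of $\Omega$. Apply the smooth case to that subdomain, and note that $E\ge B$.

**Neumann conditions.** Choose the coordinate so that $\Omega\Subset U$. Let $F:\mathbb D\to\Omega$ be a Riemann map. Put $F_r(w)=F(rw)$ and $\Omega_r=F_r(\mathbb D)$ for $0<r<1$. These domains are smooth, and $|\Omega_r|\to|\Omega|$.

Pullback by $F$ is an isomorphism $H^1(\Omega)\to H^1(\mathbb D)$. To see this, note that on either domain compactness of the embedding makes the squared $H^1$ norm equivalent to the Dirichlet integral plus the squared $L^2$ norm over a fixed relatively compact open subset. The Dirichlet integral is conformally invariant, and bounded functions with finite Dirichlet integral are dense in both spaces.

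It follows that $\mathcal Tv=F'v$ defines a compact operator $H^1(\mathbb D)\to L^2(\mathbb D)$. Put $\mathcal T_rv=F_r'v$ and $(\mathcal R_\theta v)(w)=v(e^{i\theta}w)$. With $P_r$ the Poisson kernel, Poisson's formula gives

$$\mathcal T_r=r\int_{-\pi}^{\pi}P_r(\theta)\,\mathcal R_\theta\mathcal T\mathcal R_{-\theta}\,\frac{d\theta}{2\pi}.$$

Rotations form strongly continuous unitary groups on both spaces, and $\mathcal T$ is compact. Hence $\theta\mapsto\mathcal R_\theta\mathcal T\mathcal R_{-\theta}$ is norm continuous, and $\mathcal T_r\to\mathcal T$ in norm as $r\to1$.

If $f$ is continuous on $\overline\Omega$, then multiplication by $f\circ F_r$ converges strongly on $L^2(\mathbb D)$. So $(f\circ F_r)\mathcal T_r\to(f\circ F)\mathcal T$ in norm. By complex conjugation, the same holds with $\overline{F_r'}$ in place of $F_r'$.

The pullback of the Neumann form $\mathfrak q$ of $\Omega_r$ is

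$$\int_{\mathbb D}2\big|\partial v-B(\partial\psi\circ F_r)F_r'v\big|^2+2\big|\bar\partial v+B(\bar\partial\psi\circ F_r)\overline{F_r'}v\big|^2-E(\rho\circ F_r)|F_r'v|^2.$$

It therefore converges in norm to the pullback of the form of $\Omega$. By (S), $N_N^{\le}(E;\Omega)\ge N_N^{\le}(E;\Omega_r)$ for $r$ close to $1$. This completes the proof of Theorem 4. ∎

**Proof of Theorem 1(a).** Put $\Phi=B|\Omega|/2\pi$. Every Landau level $\Lambda_n=(2n+1)B$ is admissible. If $n\ge1$ and $\Lambda_{n-1}<E\le\Lambda_n$, then (3) gives

$$N_D^<(E)\le N_D^<(\Lambda_n)\le n\Phi\le N_N^{\le}(\Lambda_{n-1})\le N_N^<(E).$$

Here $n\Phi=|\Omega|\mathcal N_B(E)$. For $E\le B$, both $N_D^<(E)$ and $\mathcal N_B(E)$ vanish. ∎

**Proof of Theorem 2.** Every $E>0$ is admissible. If $E>\lambda_k$, then (3) gives $k\le E|\Omega|/4\pi$. If $E>4\pi k/|\Omega|$, then (3) gives $N_N^{\le}(E)\ge k+1$, so $\mu_k\le E$. Letting $E$ decrease to these thresholds proves (1). ∎

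The Robin bound in the introduction follows from (4) in the same way.

**Proof of Theorem 3.** Apply case (F) with $n=\ell$. On the hemisphere, the eigenvalue $j(j+1)$ has Dirichlet multiplicity $j$ and Neumann multiplicity $j+1$. Both counts are therefore $\ell(\ell+1)/2$. ∎

## 6. Annuli: proof of Theorem 1(b)

Use Euclidean polar coordinates $(r,\theta)$. Put $t=Br^2/2$ and $A=t\,d\theta$. The annulus $\Omega=\{t_0<t<t_1\}$ has flux

$$\Phi=\frac{B|\Omega|}{2\pi}=t_1-t_0.$$

The operator decomposes into angular modes $p\in\mathbb Z$. In mode $p$, put $w(t)=t^{-p}e^t$ and write $u=e^{ip\theta}w^{-1/2}y(t)$. Then $\|u\|^2=\frac{2\pi}B\int|y|^2w^{-1}dt$, and integration by parts gives

$$\frac{\|(d-iA)u\|^2-B\|u\|^2}{2\pi}=2\int_{t_0}^{t_1}\frac{t|y'|^2}w\,dt+\Big[\frac{(p-t)|y|^2}w\Big]_{t_0}^{t_1}.\tag{14}$$

### 6.1. The Dirichlet inequality fails

Take $t_0=\varepsilon$ and $t_1=3+\varepsilon/2$. By (14), mode $p$ has an eigenvalue below $3B$ if

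$$q_p(y)=\int\big(t|y'|^2-|y|^2\big)t^pe^{-t}\,dt<0$$

for some $y$ vanishing at both endpoints.

On $(0,t_1)$, the function $y=t_1-t$ satisfies

$$q_p(y)=(p+1-t_1)\int_0^{t_1}(t_1-t)t^pe^{-t}\,dt\qquad(p\ge0).$$

This is at most $-c$ for $p=0,1$, and at most $-c\varepsilon$ for $p=2$, with $c>0$ independent of small $\varepsilon$.

For $p=1,2$, multiply $y$ by a cutoff that rises linearly from $0$ to $1$ on $[\varepsilon,2\varepsilon]$. This changes $q_p$ by $O(\varepsilon^p)$. For $p=0$, use a cutoff linear in $\log t$ on $[\varepsilon,\sqrt\varepsilon]$. This changes $q_0$ by $O(1/|\log\varepsilon|)$.

For small $\varepsilon$, all three values remain negative. Therefore

$$N_D^<(3B)\ge3>3-\varepsilon/2=|\Omega|\,\mathcal N_B(3B).$$

### 6.2. The Neumann inequality fails

Take $t_0=9/4$ and $t_1=m+1/2$, where $m$ is a large integer. Put

$$v=\frac wt,\qquad S=\frac12\int_{t_0}^{t_1}v\,dt,\qquad c_0=\frac{t_0-p}{w(t_0)},\qquad c_1=\frac{p-t_1}{w(t_1)}.$$

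The form (14) is positive definite on functions vanishing at both endpoints. On their form-orthogonal complement, it is the two-dimensional form

$$\frac{|y(t_1)-y(t_0)|^2}S+c_0|y(t_0)|^2+c_1|y(t_1)|^2.$$

Its determinant is $-c_0c_1\delta_p/S$, where

$$\delta_p=\Big[\frac w{t-p}\Big]_{t_0}^{t_1}-S.$$

We show below that, for large $m$, $\delta_p>0$ for every $p\in\mathbb Z$. Assume this for now.

If $p\notin[t_0,t_1]$, then $c_0c_1<0$. The determinant and one diagonal entry are positive, so the form is positive definite. If $3\le p\le m$, then $c_0c_1>0$. The determinant is negative, so the form has exactly one negative direction and no kernel.

Thus $N_N^{\le}(B)=m-2$. For $E$ slightly above $B$, it follows that

$$N_N^<(E)=m-2<m-\tfrac74=|\Omega|\,\mathcal N_B(E).$$

*Positivity of $\delta_p$ for $p\notin[t_0,t_1]$.* Since $w'=(t-p)v$,

$$\delta_p=\int_{t_0}^{t_1}v(t)\Big(\frac12-\frac t{(t-p)^2}\Big)dt.$$

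For $p\le-1$, the bracket is at least $1/4$. For $p=0,1,2$, the integral tends to $+\infty$ with $m$.

For $p\ge m+1\ge11$, the function $v$ decreases on $[t_0,t_1]$. The bracket is at least $1/4$ on $[t_0,6]$ and at least $-4t_1$ everywhere. Hence

$$\delta_p\ge\tfrac3{16}v(3)-4t_1^2v(6)=v(3)\big(\tfrac3{16}-4t_1^2e^32^{-p-1}\big).$$

This is positive for all $p\ge m+1$ once $m$ is large.

*Positivity of $\delta_p$ for $3\le p\le m$.* Define

$$\Psi(t)=\frac{t-p}{w(t)}\int_p^tv(s)\,ds.$$

Adding the estimates given by $\Psi(t_0)<2$ and $\Psi(t_1)<2$ yields $\delta_p>0$. So it suffices to prove that $\Psi<2$ on $(0,\infty)$. We have $\Psi(p)=0$ and

$$(t-p)\Psi'=\Psi+\frac{(t-p)^2}t(1-\Psi).$$

Suppose that $\Psi$ reaches $2$, and let $t$ be such a point nearest to $p$. There $(t-p)\Psi'\ge0$, so $(t-p)^2\le2t$.

If $v(t)\ge v(p)$, strict convexity of $v$ gives $\Psi(t)<(t-p)^2/t\le2$, a contradiction.

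If $v(t)<v(p)$, then $t>p$, because $v$ decreases on $(0,p+1]$. Also

$$t-p<(p+1)\log\frac tp\le\frac{(p+1)(t-p)}{\sqrt{pt}},$$

so $t-p<2+1/p\le7/3$. Since $w$ increases on $[p,t]$, we obtain $\Psi(t)\le(t-p)^2/p<49/27<2$. This is again a contradiction, and Theorem 1(b) follows. ∎
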